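# Exact entropy landscape of solutions in the binary perceptron problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two entropy landscapes of the binary perceptron are determined rigorously. The first counts solutions at Hamming distance $dN$ from a reference configuration, and the second counts solution-pairs at distance $dN$. For every $0<d<1$ there is a sharp threshold in the constraint density. Above it the count is zero, and below it the entropy converges to an explicit variational formula. The formula follows from a concavity property of the pattern term, which holds for matrix order parameters at every level of replica symmetry breaking. The replica symmetric landscapes of Huang, Wong and Kabashima form its first level and are always upper bounds. They are not always exact: for nearly opposite pairs they can give an entropy of about $\log 2$ where no pair exists.

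## 1. Introduction

The binary perceptron stores $\alpha N$ random patterns with $N$ binary synapses. Krauth and Mézard [1] predicted its entropy and its capacity $\alpha_s\simeq0.833$. To describe how the solutions are arranged, Huang, Wong and Kabashima [2] computed two distance landscapes under the replica symmetric (RS) ansatz. From the landscape of solution-pairs they inferred that typical solutions are isolated, a picture refined in [3]. Pairs at a given distance have also been studied for random satisfiability [4] and for the symmetric perceptron [5].

Much of this picture is now proved. The capacity was established in [6], and the entropy at small $\alpha$ in [7,8]. Isolation was proved for the symmetric perceptron in [9] and recently, by Gong and Li [10], for the present model. Their argument also bounds the number of pairs at small distances, but it does not determine the landscape. For bounded pattern potentials, the free energy of one unconstrained weight vector is given in [11]; see also [12]. That approach relies on convexity of the spin term, which is known for a single Ising vector, including at fixed magnetization [13]. General vector spin glasses with Gaussian Hamiltonians are treated in [14]. To our knowledge, none of these works gives the quenched landscapes with hard constraints.

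In this paper we obtain both landscapes for every $d\in(0,1)$ and every density other than one threshold value, for the $\pm1$ patterns of [2]. We also show that the RS landscape of pairs fails in an explicit regime.

We use no convexity of the spin term. Instead we prove that the pattern term is concave in the whole matrix-valued overlap path. Its concavity in a single scalar overlap appears in work on continuous weights [15], and Prékopa's theorem is applied to cascades for another purpose in [14]. Our upper bound adapts the interpolations of Guerra and Mourrat [16], and our lower bound is a cavity computation [17] with Panchenko's synchronization [18,19]. To reach hard constraints, we trade constraint density for margin and then repair approximate solutions. Repair with a reserved set of weights goes back to [20] and is used in [6]. Linear programming followed by discrepancy rounding is used in [21].

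Section 2 defines the two counting problems. Section 3 states and derives the exact formula. Section 4 compares it with the RS landscape, and Section 5 concludes. Three lemmas are derived in the appendices.

## 2. Problem definition

The patterns $\xi^\mu$, $\mu\le P=\lfloor\alpha N\rfloor$, are independent and uniform on $\{\pm1\}^N$. With all outputs gauged to $+1$, a vector $J\in\{\pm1\}^N$ is a solution if $\xi^\mu\cdot J>0$ for every $\mu$. All results also hold with $\ge$ in place of $>$.

Fix $d\in(0,1)$ and put $\rho=1-2d$. We treat both landscapes together, using spins $\sigma_i\in\{\pm1\}^D$.

- For the landscape from a reference configuration, gauged to $(1,\dots,1)$, take $D=1$ and $\sigma_i=J_i$.
- For the landscape of ordered solution-pairs, take $D=2$ and $\sigma_i=(J_i^1,J_i^2)$.

The *label* $\phi(\sigma_i)$ is the product of the components of $\sigma_i$. Let $\Omega_N$ be the set of configurations with exactly $\lfloor dN\rfloor$ negative labels. We study

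$$\mathcal N=\#\{\sigma\in\Omega_N:\ y_\mu(\sigma)\in(0,\infty)^D\text{ for all }\mu\},\qquad y_\mu(\sigma)=\frac1{\sqrt N}\sum_i\xi_i^\mu\sigma_i .$$

The overlap is the matrix $R(\sigma,\sigma')=N^{-1}\sum_i\sigma_i\sigma_i'^{T}$, written $R_{\ell\ell'}$ for replicas $\ell,\ell'$. On $\Omega_N$ the self-overlap is a constant $Q_N=Q+O(1/N)$, where $Q=1$ for $D=1$ and $Q=\begin{pmatrix}1&\rho\\\rho&1\end{pmatrix}$ for $D=2$.

We write $A\cdot B=\operatorname{tr}A^TB$, $\preceq$ for the semidefinite order, and $\mathbf 1=(1,\dots,1)\in\mathbb R^D$. "With high probability" means with probability tending to one as $N\to\infty$.

We also need soft constraints. Let $\mathcal F$ be the class of smooth concave functions $f:\mathbb R^D\to(-\infty,0]$ whose derivatives of every positive order are bounded. For $f\in\mathcal F$, set

$$Z_N(f)=\sum_{\sigma\in\Omega_N}\exp\sum_{\mu\le P} f(y_\mu(\sigma)).$$

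## 3. Distance landscapes at arbitrary constraint density

### 3.1. Variational formula for $s(d)$

Take a partition $0=m_0<\dots<m_k=1$ and put $w_j=m_j-m_{j-1}$. A *chain* is a sequence of symmetric $D\times D$ matrices $0=q_0\preceq q_1\preceq\dots\preceq q_k$. We identify it with the step path equal to $q_j$ on $[m_{j-1},m_j)$. For two paths put $[q,h]=\int_0^1q(t)\cdot h(t)\,dt$. With $Z\sim N(0,C)$, define

$$T_{m,C}\,g(z)=\frac1m\log\mathbb E\,e^{mg(z+Z)},\qquad T_{0,C}\,g(z)=\mathbb E\,g(z+Z).$$

The pattern term, for $q_k\preceq Q$, and the spin term, for any chain $h$ and any $x\in\mathbb R$, are

$$V_f(q)=T_{m_0,q_1-q_0}\cdots T_{m_{k-1},q_k-q_{k-1}}T_{1,Q-q_k}f\,(0),\tag1$$

$$\Lambda(h,x)=T_{m_0,h_1-h_0}\cdots T_{m_{k-1},h_k-h_{k-1}}g_x\,(0)-\tfrac12Q\cdot h_k-x\rho,\tag2$$

where $g_x(z)=\log\sum_{\sigma\in\{\pm1\}^D}e^{\sigma\cdot z+x\phi(\sigma)}$. Put

$$\Phi_f(q,h,x)=\alpha V_f(q)+\tfrac12[q,h]+\Lambda(h,x),$$

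$$\mathcal P_k(f)=\inf_{m,h,x}\ \sup_q\ \Phi_f(q,h,x),\qquad\mathcal P(f)=\inf_k\mathcal P_k(f).\tag3$$

Here $q$ and $h$ are chains on the same partition $m$, with $k$ steps. The hard constraint is the function $f_\infty$ equal to $0$ on $[0,\infty)^D$ and to $-\infty$ elsewhere. Define

$$s_k(d)=\mathcal P_k(f_\infty),\qquad s(d)=\inf_k s_k(d).$$

**Theorem 1.** *For $D\in\{1,2\}$ and every $d\in(0,1)$ there is $\alpha_c(d)\in(0,1]$ with the following properties.*

1. *If $\alpha<\alpha_c(d)$, then $s(d)\ge0$ and $N^{-1}\log\mathcal N\to s(d)$ in probability.*
2. *If $\alpha>\alpha_c(d)$, then $s(d)=-\infty$ and $\mathcal N=0$ with high probability.*

The rest of this section proves the theorem.

### 3.2. Concavity of the pattern term

Let $f\in\mathcal F$. Put $q_{k+1}=Q$, $C_j=q_{j+1}-q_j$, $u_{k+1}=f$ and $u_j=T_{m_j,C_j}u_{j+1}$, so that $V_f(q)=u_0(0)$.

Define a Markov chain by $X_0=0$ and $X_{j+1}=X_j+Z_j$, where the law $N(0,C_j)$ of $Z_j$ is tilted by $e^{m_j(u_{j+1}(X_{j+1})-u_j(X_j))}$. Differentiating the recursion shows that $\nabla u_j(X_j)$ is a bounded martingale. Hence

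$$p_j(q)=\mathbb E\,\nabla u_j(X_j)\nabla u_j(X_j)^T\qquad(1\le j\le k+1)$$

is nondecreasing in $j$. The chain $p(q)=(p_1,\dots,p_k)$, viewed as a path, is unchanged when the partition is refined.

**Lemma 1.** *For a fixed partition, $u_0(z)$ is jointly concave in $(z,q)$. The derivative of $V_f$ in a direction $\Delta$ is $-\frac12[p(q),\Delta]$. Moreover,*

$$\operatorname{tr}(p_{j+1}-p_j)\le\|\nabla^2f\|_\infty^2\operatorname{tr}(q_{j+1}-q_j).\tag4$$

The derivation is in Appendix A. Passing to a common partition, any two step paths satisfy

$$V_f(q')\le V_f(q)-\tfrac12[p(q),q'-q].\tag5$$

Also, $V_f$ is Lipschitz in $L^1$. It therefore extends to the set $\mathcal Q$ of all nondecreasing paths with values between $0$ and $Q$. Put

$$W(h)=\sup_{q\in\mathcal Q}\Big\{\alpha V_f(q)+\tfrac12[q,h]\Big\},\qquad L(h)=\inf_x\Lambda(h,x).$$

Inequality (5) has two consequences.

First, averaging $q$ over the steps of $h$ preserves $[q,h]$ and does not decrease $V_f$. To see this, apply (5) at the averaged path, where the linear term vanishes. Thus $\mathcal P(f)=\inf_h\{L(h)+W(h)\}$, with the infimum over step paths.

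Second, every stationary point in $q$ is a global maximum:

$$h=\alpha p(q)\quad\Longrightarrow\quad W(h)=\alpha V_f(q)+\tfrac12[q,h].\tag6$$

### 3.3. Computation of the free energy for soft constraints

**Proposition 2.** *For $f\in\mathcal F$, $N^{-1}\log Z_N(f)\to\mathcal P(f)$ in $L^1$, for both $\pm1$ and standard Gaussian patterns.*

Adding a pattern changes $\log Z_N$ by $\log\langle e^{f(y)}\rangle$, where $\langle\cdot\rangle$ is the Gibbs average. This change lies between $\langle f(y)\rangle$ and $0$, so its second moment is bounded. The Efron–Stein inequality gives $\operatorname{Var}\log Z_N=O(N)$. The same bound lets us use a Poisson number of patterns with mean $\alpha N$.

The third derivative of $\log Z_N$ in one pattern entry is $O(N^{-3/2})$. Replacing the entries one at a time by Gaussians thus changes $\mathbb E\log Z_N$ by $O(\sqrt N)$. It remains to find the limit of $N^{-1}\mathbb E\log Z_N$ for a Poisson number of Gaussian patterns.

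**Facts about cascades.** Let $(v_\gamma)_{\gamma\in\mathbb N^{k-1}}$ be the Ruelle cascade with parameters $m_1,\dots,m_{k-1}$. Let $\gamma\wedge\gamma'$ be one plus the length of the common prefix of $\gamma$ and $\gamma'$. We use the following standard results: (F1)–(F3) are in [18] and [7, Ch. 14], and (F4) is in [19], building on [18, Chs. 2–3].

**(F1)** Let $Y(\gamma)$ be a Lipschitz function of independent Gaussian increments along the branch to $\gamma$. Then $\mathbb E\log\sum_\gamma v_\gamma e^{Y(\gamma)}$ is given by the recursion in (2), and it is additive over independent fields. Given the increment at the root, the centered moments of the logarithm are bounded in terms of $m$ alone.

**(F2)** Sample two leaves with weights $v_\gamma e^{Y(\gamma)}$ and average over the disorder. Then $\gamma^1\wedge\gamma^2=j$ has probability $w_j$. Given this event, the two branches follow the tilted Markov chain, coincide up to step $j$, and are conditionally independent afterwards. Independent fields that enter $Y$ additively remain independent.

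**(F3)** Let $\mathbb P_q$ be the law of the array with $R_{\ell\ell}=Q$ and $R_{\ell\ell'}=q_{\gamma^\ell\wedge\gamma^{\ell'}}$ for $\ell\ne\ell'$. The map $q\mapsto\mathbb P_q$ extends continuously, in $L^1$, to $\mathcal Q$.

Suppose that a random measure is tilted by the exponential of a Lipschitz function of an independent Gaussian field with bounded covariance. Then the expected logarithm of the normalizing constant is continuous in the law of the covariance array. So are tilted averages of continuous functions of polynomial growth. In particular, if the overlap array converges to $\mathbb P_q$, then $\mathbb E\log\langle e^{f(y)}\rangle\to V_f(q)$ for a fresh pattern $y$.

**(F4)** There is a Gaussian perturbation $H_N^\omega(\sigma)$, with parameter $\omega\in[1,2]^{\mathbb N}$ and covariance $N^{2/3}c_\omega(R)$, where the $c_\omega$ are uniformly bounded and Lipschitz. Add it to a random Hamiltonian on $\Omega_N$, and suppose that the log partition function has variance $O(N)$ uniformly in bounded $\omega$. Then there are $\delta_N(\omega)\ge0$ whose average over uniform $\omega$ tends to zero, with the following property. Whenever $\delta_N(\omega_N)\to0$, every limit law of the overlap array is $\mathbb P_q$ for some $q\in\mathcal Q$.

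The perturbation changes $\mathbb E\log Z_N$ by $O(N^{2/3})$. In both uses below, the variance condition follows from the bound above, (F1) and Gaussian concentration.

**Upper bound.** Fix a chain $h$. Let $\zeta_i(\gamma)$ be independent Gaussian fields with covariance $h_{\gamma\wedge\gamma'}$. With $M_t$ Poisson of mean $t\alpha N$, set

$$\varphi(t)=\frac1N\mathbb E\log\sum_{\sigma,\gamma}v_\gamma\exp\Big\{\sum_{\mu\le M_t}f(y_\mu)+\sqrt{1-t}\sum_i\sigma_i\cdot\zeta_i(\gamma)-\frac{(1-t)N}2Q_N\cdot h_k+H_N^\omega\Big\}.$$

At $t=0$, insert the factor $e^{x\sum_i(\phi(\sigma_i)-\rho)}$ and drop the distance constraint. By (F1), $\varphi(0)\le\Lambda(h,x)+o(1)$. Differentiating the Poisson law and integrating by parts gives

$$\varphi'(t)=\alpha\,\mathbb E\log\langle e^{f(y)}\rangle+\tfrac12\mathbb E\langle R_{12}\cdot h_{\gamma^1\wedge\gamma^2}\rangle.$$

Fix $t$ and take a subsequence as in (F4), with limit $\mathbb P_q$. The first term tends to $\alpha V_f(q)$. By (F2), the second tends, along a further subsequence, to $\frac12\mathbb E\,q(U)\cdot h(U')$ for some coupling of uniform variables $U,U'$.

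The function $q(t)\cdot h(t')$ is supermodular, since positive semidefinite matrices have nonnegative inner product. Its expectation is therefore largest when $U=U'$. Hence the $\omega$-average of $\varphi'(t)$ has upper limit at most $W(h)$. Since $\varphi'$ is bounded, Fatou's lemma gives

$$\limsup N^{-1}\mathbb E\log Z_N\le L(h)+W(h).$$

**Lower bound.** Let $\Omega_{n,l}$ be the set of $n$ spins with $l$ negative labels, and let $Q'$ be its self-overlap. Define

$$L_{n,l}(h)=\frac1n\mathbb E\log\sum_\gamma v_\gamma\sum_{\tau\in\Omega_{n,l}}e^{\sum_i\tau_i\cdot\zeta_i(\gamma)}-\tfrac12Q'\cdot h_k.$$

**Lemma 3.** *If $l/n\to d$, then $L_{n,l}(h)\to L(h)$, uniformly over step paths $h$ with a common bound.*

The derivation is in Appendix B.

*Step 1: the cavity increment.* Fix $n$. We have $\Omega_{N+n}\supset\Omega_N\times\Omega_{n,l}$ with $l=dn+O(1)$. Let $\langle\cdot\rangle$ refer to the perturbed system on $\Omega_N$ with a Poisson number $M$ of patterns, of mean $\alpha(N+n)$. With perturbations included,

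$$\mathbb E\log Z_{N+n}-\mathbb E\log Z_N\ge A_1+A_2+o(1),$$

$$A_1=\alpha n\,\mathbb E\log\langle e^{f(y)}\rangle,\qquad A_2=\mathbb E\log\Big\langle\sum_{\tau\in\Omega_{n,l}}\exp\sum_\mu\big[f(y_\mu^+)-f(y_\mu)\big]\Big\rangle .$$

Here $y_\mu^+=(N+n)^{-1/2}(\sqrt N\,y_\mu+\sum_{i\le n}g_{\mu i}\tau_i)$, with fresh standard Gaussians $g_{\mu i}$. The $o(1)$ term covers two replacements. The covariances of $H^\omega_{N+n}$ and $H_N^\omega$ differ by $O(N^{-1/3})$. Poisson laws with means $\alpha N+O(1)$ are within $o(1)$ of each other in total variation.

By telescoping, $\liminf N^{-1}\mathbb E\log Z_N$ is at least $1/n$ times the lower limit of the $\omega$-average of $A_1+A_2$. Since $A_1+A_2$ is bounded, we can choose $\omega_N$ with $\delta_N(\omega_N)\to0$ at which it exceeds its average by at most $o(1)$. Pass to a subsequence that realizes the lower limit, on which $l$ is fixed and the overlap array tends to some $\mathbb P_q$. Then $A_1\to\alpha nV_f(q)$.

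*Step 2: expansion of $A_2$.* We may restrict to the event that $M\le2\alpha N$ and the pattern matrix has norm $O(\sqrt N)$, since its complement is exponentially rare. Put

$$B_{\ell\ell'}=\frac1N\sum_\mu\nabla f(y_\mu(\sigma^\ell))\nabla f(y_\mu(\sigma^{\ell'}))^T,\qquad K(\sigma)=\frac1N\sum_\mu\big[Q\cdot\nabla^2f(y_\mu)-y_\mu\cdot\nabla f(y_\mu)\big].$$

Both are bounded on this event. By Taylor's formula, the exponent in $A_2$ equals

$$\sum_{i\le n}\tau_i\cdot\eta_i(\sigma)+\frac n2K(\sigma)+O(1)+\mathrm{err},\qquad\eta_i(\sigma)=\frac1{\sqrt N}\sum_\mu g_{\mu i}\nabla f(y_\mu).\tag7$$

The $O(1)$ term comes from $n(Q'-Q)$ and is bounded independently of $n$. For each $(\sigma,\tau)$ we have $\mathbb E_g\,\mathrm{err}^2=O(1/N)$. Given the old patterns, the $\eta_i$ are independent Gaussian fields with covariance array $(B_{\ell\ell'})$.

Any term that tends to zero in mean square can be dropped from (7) in a lower bound. Indeed, Jensen's inequality gives

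$$\log\langle e^{Y+E}\rangle\ge\log\langle e^Y\rangle-\langle|E|e^Y\rangle\langle e^{-Y}\rangle,$$

and the remaining exponent $Y$ has bounded exponential moments.

*Step 3: the limits of $B$ and $K$.* Choose step paths $q^i\to q$ and put $h^i=\alpha p(q^i)$. By (4), $h^i_j=\theta_i(\operatorname{tr}q^i_j)$ for matrix-valued functions $\theta_i$ that are uniformly bounded and Lipschitz. Along a subsequence, $\theta_i\to\theta$ uniformly, and the terminal values $B^i=\alpha p_{k+1}(q^i)$ tend to a matrix $B$. Note that $B^i\succeq h^i_k$.

Expand $\mathbb E\langle|B_{12}-\theta(\operatorname{tr}R_{12})|^2\rangle$ as a sum over patterns. The Mecke formula for the Poisson law expresses it, up to $o(1)$, through averages tilted by at most two fresh patterns. By (F3), it is thus a continuous functional of the law of the overlap array.

We evaluate this functional at $\mathbb P_{q^i}$ using (F2). Given $\gamma^1\wedge\gamma^2=j$, the two patterns are independent. By the martingale property, each gives $\nabla f\,\nabla f^T$, taken at the two replicas, the mean $p_j(q^i)$. The value is therefore $\sum_jw_j|h_j^i-\theta(\operatorname{tr}q_j^i)|^2$, which tends to zero. Consequently,

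$$B_{12}-\theta(\operatorname{tr}R_{12})\to0\quad\text{in mean square}.$$

The same computation with one replica shows that $B_{11}\to B$ and that $K$ tends to a constant, both in mean square. Gaussian integration by parts in the old patterns identifies this constant:

$$\mathbb E\langle K\rangle=\mathbb E\langle R_{12}\cdot B_{12}-Q\cdot B_{11}\rangle+o(1)\ \longrightarrow\ \lim_i\,[q^i,h^i]-Q\cdot B.$$

*Step 4: conclusion.* The array $(B_{\ell\ell'})$ has the same limit as the cascade arrays with off-diagonal path $h^i$ and diagonal $B^i$. By (F3),

$$\frac1n\mathbb E\log\Big\langle\sum_\tau e^{\sum_{i\le n}\tau_i\cdot\eta_i}\Big\rangle\longrightarrow\lim_iL_{n,l}(h^i)+\tfrac12Q'\cdot B.$$

Collecting the terms,

$$\liminf\frac1N\mathbb E\log Z_N\ge\lim_i\Big\{\alpha V_f(q^i)+\tfrac12[q^i,h^i]+L_{n,l}(h^i)\Big\}-\frac Cn.$$

By (6), the first two terms add up to $W(h^i)$. This is the decisive use of concavity. The paths $h^i$ are bounded by $\alpha\|\nabla f\|_\infty^2$, so Lemma 3 makes the right side at least $\mathcal P(f)-o(1)$ as $n\to\infty$. This proves Proposition 2. ∎

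### 3.4. Computation of $s(d)$ for hard constraints

Fix a smooth convex function $\chi$ that vanishes exactly on $(-\infty,0]$ and has slope one on $[1,\infty)$. For a margin $\kappa$, put

$$\psi_\kappa(y)=\sum_{a\le D}\chi(\kappa-y^a),\qquad S(\alpha,\kappa)=\inf_{\beta>0}\mathcal P(-\beta\psi_\kappa).$$

This function is nonincreasing in $\alpha$ and $\kappa$. It has three further properties.

**(a)** $S(\alpha,0)=s(d)$. For a fixed partition, the continuous functions $V_{-\beta\psi_0}$ decrease to $V_{f_\infty}$ on a compact set of chains. The suprema in (3) therefore converge, and the infima commute.

**(b)** $S$ is concave in $\kappa$. The margin is a shift of $z$ in Lemma 1. Maximizing a jointly concave function over $q$ preserves concavity, and so does taking infima.

**(c)** Let $e_N=N^{-1}\mathbb E\min_\sigma\sum_\mu\psi_\kappa(y_\mu)$. If $e_N\to0$ then $S\ge0$, and otherwise $S=-\infty$. This holds for either pattern law, by Proposition 2 and

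$$-\beta e_N\le N^{-1}\mathbb E\log Z_N(-\beta\psi_\kappa)\le D\log2-\beta e_N .$$

Define $\alpha_c(d)=\sup\{\alpha:S(\alpha,0)>-\infty\}$. Since $\mathcal N\le Z_N(-\beta\psi_0)$ for every $\beta$, Proposition 2 gives the upper bound in Theorem 1. If $S(\alpha,0)=-\infty$, some $\beta$ has $\mathcal P(-\beta\psi_0)<0$, and so $\mathcal N=0$ with high probability. The lower bound needs two more steps.

**Trading density for margin.** We claim that if $\alpha<\alpha'$ and $S(\alpha',0)>-\infty$, then $S(\alpha,\kappa)>-\infty$ for some $\kappa>0$.

Take $P'=\lfloor\alpha'N\rfloor$ Gaussian patterns $g_\mu$. Let $\bar g$ be the mean of the first $P$ of them, and $\bar g'$ the mean of all. The vectors

$$\tilde g_\mu=g_\mu-\bar g+\sqrt{P'/P}\;\bar g',\qquad\mu\le P,$$

are again independent standard Gaussians. Indeed, $(g_\mu-\bar g)_{\mu\le P}$ is independent of $\bar g'$, and $\sqrt{P'/P}\,\bar g'$ has the law of $\bar g$.

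Choose $\sigma$ uniformly among the minimizers of $\sum_{\mu\le P'}\psi_0(y_\mu)$. Let $\bar y$ and $\bar y'$ be the corresponding means of its $y_\mu$. These $y_\mu$ are exchangeable, and the operator norm bound gives $\mathbb E\sum_\mu|y_\mu|^2=O(N)$. Hence $\bar y-\bar y'\to0$ in probability.

A union bound over the $2^N$ weight vectors gives $a_0>0$ such that, with high probability, $\sum_{\mu\le P'}|y^a_\mu|\ge a_0P'$ for all configurations and all $a$. By (c), the negative parts of the $y_\mu^a$ of our $\sigma$ sum to $o(N)$. Therefore $\bar y'\ge(a_0-o(1))\mathbf 1$ componentwise.

For the new patterns it follows that, with high probability, $\tilde y_\mu\ge y_\mu+\kappa\mathbf 1$ for all $\mu\le P$, where $\kappa=\frac12a_0(\sqrt{\alpha'/\alpha}-1)$. Their minimal energy at margin $\kappa$ is thus $o(N)$ in probability. It is also $o(N)$ in mean, since it is dominated by the energy of a fixed configuration. The claim follows from (c).

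A finite concave function is continuous in the interior of its domain. By (a) and (b), we conclude that

$$\lim_{\kappa\downarrow0}S(\alpha,\kappa)=s(d)\ge0\qquad\text{for }\alpha<\alpha_c(d).\tag8$$

**Repairing approximate solutions.** Return to $\pm1$ patterns. Put $\vartheta=\frac14\min(d,1-d)$ and $n=\lfloor\vartheta\epsilon N\rfloor$. Define a $P\times n$ matrix by $\Xi_{\mu j}=\xi^\mu_{2j-1}-\xi^\mu_{2j}$.

**Lemma 4.** *Fix $\kappa>0$ and $\bar\alpha>0$. For all sufficiently small $\epsilon$ and all $\alpha\le\bar\alpha$, the following holds with high probability. For every $c\in[0,\infty)^P$ with $|c|^2\le\epsilon^3N$ there is $\tau\in\{\pm1\}^n$ such that $(\Xi\tau)_\mu/\sqrt N\ge c_\mu-\kappa/4$ for all $\mu$.*

The derivation is in Appendix C.

Let $\alpha<\alpha_c(d)$, and take $\kappa>0$ with $S(\alpha,\kappa)\ge0$. Sample $\sigma$ from the Gibbs measure of $-\beta\psi_\kappa$. Its entropy is at most $ND\log2$, and $\mathbb E\log Z_N\ge-o(N)$. Hence $\mathbb E\langle\psi_\kappa(y_1)\rangle\le C/\beta$ for large $N$.

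Reweighting by $e^{-\beta\psi_\kappa(y_1)}$ can only lower the average of $\psi_\kappa(y_1)^4$. Comparing with the system without the first pattern gives $\mathbb E\langle\psi_\kappa(y_1)^4\rangle\le C$, uniformly in $\beta$. By Hölder's inequality, the second moment of $\psi_\kappa(y_1)$ is small for large $\beta$. Since $t_+^2\le\eta+C_\eta\chi(t)^2$ for every $\eta>0$,

$$\limsup_N\mathbb E\big\langle\max_a(\kappa-y_1^a)_+^2\big\rangle\le\delta(\beta),\qquad\delta(\beta)\to0\ \text{ as }\beta\to\infty.\tag9$$

We now overwrite $\sigma$ on the set $I$ of the first $\lfloor\epsilon N\rfloor$ sites.

- For $j\le n$, the sites $2j-1$ and $2j$ receive $\tau_j\mathbf 1$ and $-\tau_j\mathbf 1$. Their number of negative labels does not depend on $\tau$.
- The first $l$ of the remaining sites of $I$ receive a fixed spin with negative label, and the others receive $\mathbf 1$. We choose $l$ to keep the configuration in $\Omega_N$.

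Under $\mathbb E\langle\cdot\rangle$ the sites are exchangeable, so $I$ behaves as a uniform sample without replacement. With high probability it contains $d|I|+O(N^{2/3})$ negative labels. By the choice of $\vartheta$, the required $l$ then exists, and it lies within $O(N^{2/3})$ of a deterministic value $l_0$.

By Hoeffding's inequality for sampling without replacement, the old contribution of $I$ to $y_\mu$ is $(|I|/N)y_\mu$ plus a subgaussian error of variance $O(\epsilon)$. For $l=l_0$, the new contribution of the unpaired sites is also subgaussian with variance $O(\epsilon)$. Changing $l_0$ to $l$ changes the vector $(y_\mu)_\mu$ by $O(N^{1/3})$ in Euclidean norm, because the pattern matrix has norm $O(\sqrt N)$ with high probability.

Let $y'_\mu$ be the new value without the paired sites, and put $c_\mu=\max_a(\kappa/2-y_\mu'^a)_+$. For $\epsilon\le1/4$ we have $(1-|I|/N)y^a_\mu\ge\frac34\kappa-(\kappa-y_\mu^a)_+$. Together with (9), this shows that, outside an event of vanishing probability,

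$$\mathbb E\langle|c|^2\rangle\le CN\big(\delta(\beta)+e^{-\kappa^2/(C\epsilon)}+o(1)\big).$$

Choose $\epsilon$ small and then $\beta$ large. By Markov's inequality, with probability as close to one as we wish, the configurations with $|c|^2\le\epsilon^3N$ have Gibbs mass at least $1/2$. All Boltzmann weights are at most one, so there are at least $Z_N/2$ of them.

Lemma 4 turns each of these into a configuration in $\Omega_N$ with all components $y_\mu^a\ge\kappa/4$, changing only the sites in $I$. Hence

$$\mathcal N\ge\tfrac12\,2^{-D\epsilon N}Z_N(-\beta\psi_\kappa).$$

By Proposition 2, the exponential rate of the right side is at least $S(\alpha,\kappa)-D\epsilon\log2$. Now (8) gives the lower bound in Theorem 1.

It remains to locate $\alpha_c$. The same construction with $\beta=0$ and $\kappa=1$ has $\mathbb E\langle|c|^2\rangle\le CP+o(N)$. It produces a solution with probability at least $1/2$ when $\alpha$ is small compared with $\epsilon^3$, so $\alpha_c>0$. For $\alpha>1$ the expected number of solutions tends to zero, so $\alpha_c\le1$. This proves Theorem 1. ∎

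## 4. Replica symmetric landscape of solution-pairs

For $k=1$, the functional $\Phi_{f_\infty}$ is the RS entropy of [2]. When $D=1$, our $h$ is their $\hat q$. When $D=2$, their parameters $(q,r,R,\hat q,\hat r,\hat R)$ correspond to

$$q_1=\begin{pmatrix}q&r\\r&q\end{pmatrix},\qquad h_1=\begin{pmatrix}\hat q&\hat r/2\\\hat r/2&\hat q\end{pmatrix},\qquad x=\hat R-\frac{\hat r}2,\qquad\rho=R.$$

Their equations for $\hat q$ and $\hat r$ read $h_1=\alpha p(q_1)$.

**Theorem 2.**

1. *For $D\in\{1,2\}$, every solution of the RS saddle point equations with $0\preceq q_1\prec Q$ gives an entropy at least $s_1(d)$, and hence at least $s(d)$.*
2. *Let $D=2$, $d=1-\varepsilon$ and $\alpha=c\,\varepsilon\log(1/\varepsilon)$, where $1/\log2<c<2$ is fixed. For small $\varepsilon$ we have $s(d)=-\infty$, and with high probability no solution-pair lies at distance $\lfloor dN\rfloor$. Nevertheless, $\liminf_{\varepsilon\to0}s_1(d)\ge\log2$.*

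For the first part, $V_{f_\infty}$ is concave as a limit of concave functions. For $q_1\prec Q$, Gaussian integration by parts shows that its gradient is $-\frac12p(q_1)$. So an RS saddle point attains the supremum over $q$ in (3). The next two subsections prove the second part. We write $\mathsf H$ for the binary entropy in natural units.

### 4.1. Annealed bound for the midpoint

If $J^1$ and $J^2$ are solutions, their midpoint $u=(J^1+J^2)/2$ satisfies $\xi^\mu\cdot u\ge0$ for every $\mu$. It lies in $\{0,\pm1\}^N$ and has $\varepsilon N+O(1)$ nonzero entries. The expected number of such vectors is

$$\exp N\big[\mathsf H(\varepsilon)+\varepsilon\log2-\alpha\log2+o(1)\big].$$

Since $\mathsf H(\varepsilon)\sim\varepsilon\log(1/\varepsilon)$ and $c\log2>1$, the exponent is negative for small $\varepsilon$, and it stays negative at slightly smaller $\alpha$. Thus $\alpha>\alpha_c(d)$, and Theorem 1 gives $s(d)=-\infty$.

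### 4.2. Replica symmetric computation of $s(d)$

We bound $\sup_q\Phi_{f_\infty}$ from below, uniformly in $h$ and $x$. Use the coordinates $u=(\sigma^1+\sigma^2)/2$ and $v=(\sigma^1-\sigma^2)/2$. Then $Q=\operatorname{diag}(\varepsilon,1-\varepsilon)$, and the constraint is $y_u\ge|y_v|$. The field of covariance $h$ acts as

$$a_1\frac{uz_1}{\sqrt\varepsilon}+a_2\frac{vz_2}{\sqrt{1-\varepsilon}},$$

where $a_1,a_2\ge0$ and $z_1,z_2$ are standard Gaussians, possibly correlated. Choose $q$ so that $Q-q=\operatorname{diag}(\varepsilon\delta_1,(1-\varepsilon)\delta_2)$ with $\delta_1,\delta_2\in(0,1]$. Then

$$\tfrac12h\cdot(q-Q)=-\tfrac12(a_1^2\delta_1+a_2^2\delta_2).$$

Define $t$ by $\mathbb P(|z_1|>t)=\varepsilon$, and fix $b\in(0,1)$. We bound $g_x$ by the Gibbs variational principle with the following trial law. If $|z_1|>t$, take $u=\operatorname{sgn}z_1$. Otherwise take $u=0$, and $v=\operatorname{sgn}z_2$ with probability $(1+b)/2$. The mean label is $\rho$, so $x$ drops out. For small $\varepsilon$,

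$$\mathbb E\,g_x-x\rho\ge(1-\varepsilon)\mathsf H\Big(\frac{1+b}2\Big)+a_1t\sqrt\varepsilon+\frac{a_2b}2 .$$

Take $\delta_1=\min(1,t\sqrt\varepsilon/a_1)$ and $\delta_2=\min(1,b/(2a_2))$. The terms of $\Phi$ other than $\alpha V$ then add up to at least

$$(1-\varepsilon)\mathsf H\Big(\frac{1+b}2\Big)+\frac{\varepsilon t^2}2\Big(\frac1{\delta_1}-1\Big)+\frac{b^2}8\Big(\frac1{\delta_2}-1\Big).\tag{10}$$

For any $\eta>0$, the constraint holds when $y_u/\sqrt\varepsilon\in[\eta,2\eta]$ and $|y_v|/\sqrt{1-\varepsilon}\le\eta\sqrt\varepsilon$. Given the frozen part of the field, these two variables are independent Gaussians with variances $\delta_1$ and $\delta_2$. Jensen's inequality, applied to their densities on these intervals, gives

$$V_{f_\infty}(q)\ge\log\frac{\eta^2\sqrt\varepsilon}\pi-\frac{1+4\eta^2}2\Big(\frac1{\delta_1}+\frac1{\delta_2}\Big).\tag{11}$$

As $\varepsilon\to0$, we have $\varepsilon t^2/2\sim\alpha/c$. Since $c<2$, we can fix $\eta$ with $(1+4\eta^2)/2<1/c$. For small $\varepsilon$, the coefficients of $1/\delta_1$ and $1/\delta_2$ in $(10)+\alpha\,(11)$ are then positive. Therefore

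$$s_1(d)\ge(1-\varepsilon)\mathsf H\Big(\frac{1+b}2\Big)-O\big(\alpha\log(1/\varepsilon)\big).$$

Letting $\varepsilon\to0$ and then $b\to0$ proves Theorem 2. ∎

## 5. Discussion and Conclusion

Both distance landscapes of the binary perceptron are given by the single formula (3). The formula also locates the density $\alpha_c(d)$ at which solutions or solution-pairs at distance $dN$ disappear. Since $s(d)$ is either nonnegative or $-\infty$, one trial choice of $(m,h,x)$ with a negative supremum is enough to exclude that distance.

The RS curves of [2] are rigorous upper bounds, including on their non-concave branch, because we fix the distance rather than the coupling field. However, the zero of the RS entropy does not always give the largest distance between solutions. A nearly opposite pair needs a sparse midpoint that itself classifies every pattern. The entropy of the midpoints can run out while the RS entropy of the pairs is still large, and levels $k\ge2$ are then needed in (3).

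We have not treated the single density $\alpha=\alpha_c(d)$, where our argument gives only the upper bound. We have also not determined the region in which $k=1$ is exact, or the number of levels needed outside it. These are now questions about the deterministic variational problem (3).

## Appendix A. Derivation of Lemma 1

By continuity, we may assume that every $C_j$ is positive definite. Move $q_j$ to $q_j+t\Delta_j$, with $\Delta_0=\Delta_{k+1}=0$, and write $u_j(z,t)$ for the resulting functions. Define

$$a_j(\cdot,t)=T_{m_j,\,C_j+t\Delta_{j+1}}\,u_{j+1}(\cdot,t).$$

Then $a_0=u_0$, and $a_k$ does not depend on $t$. Near $t=0$, all derivatives of positive order of these functions are bounded.

Call a function of $(z,t)$ *good* if its Hessian is negative semidefinite at every point $(z,0)$. We show by downward induction that every $a_j$ is good.

**Smoothing preserves goodness.** For fixed $m$ and $C$, the operator $T_{m,C}$ preserves joint concavity in $(z,t)$. This is Prékopa's theorem [22] for $m>0$, and it is immediate for $m=0$. If $G$ is good with bounded third derivatives, then $G-\eta(|z|^2+t^2)$ is concave on a strip around $t=0$. Applying $T_{m,C}$ and letting $\eta\to0$ shows that $T_{m,C}G$ is good. In particular, $a_k$ is good.

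**Moving one level.** Fix $1\le j\le k$. Write $g=a_j$, $\Delta=\Delta_j$, $m=m_j$, $m'=m_{j-1}$ and $w=m-m'$. Let $g''$ be the Hessian in $z$, and put

$$e=\tfrac12\nabla g^T\Delta\nabla g,\qquad\mathsf D=(\Delta\nabla g)\cdot\nabla,$$

$$A_m=\tfrac12\Delta\cdot g''+me,\qquad L_m=\tfrac12\Delta\cdot\nabla^2+m\mathsf D.$$

By the heat equation, increasing the covariance in $T_{m,C}$ by $t\Delta$ acts, to second order in $t$, as $g\mapsto g+tA_m+\frac12t^2L_mA_m$. This map may be applied before or after $T_{m,C}$, because $\Delta\cdot\nabla^2$ commutes with Gaussian convolution.

We obtain $u_j$ from $a_j$ by this map with parameters $(m,-t)$. We then obtain $a_{j-1}$ by the map with parameters $(m',t)$, followed by $T_{m',C_{j-1}}$. Thus $a_{j-1}=T_{m',C_{j-1}}G+O(t^3)$, also after differentiating in $z$, where

$$G=g+t(A_{m'}-A_m)+t^2\Big(\tfrac12L_mA_m-L_{m'}A_m+\tfrac12L_{m'}A_{m'}\Big).$$

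The last bracket equals $\frac w2(\mathsf DA_m-L_{m'}e)$. Use the identity

$$\Delta\cdot\nabla^2e=\operatorname{tr}(\Delta g''\Delta g'')+\mathsf D(\Delta\cdot g'')$$

and put $b=w\Delta\nabla g$. The third derivatives cancel, leaving

$$G=g-twe+\frac{t^2}2\Big(b^Tg''b-\frac w2\operatorname{tr}(\Delta g''\Delta g'')\Big).\tag{A.1}$$

Here $g$ and $e$ still depend on $t$. At $t=0$, differentiation gives

$$\nabla G_t=\nabla g_t-g''b,\qquad G_{tt}=g_{tt}-2b\cdot\nabla g_t+b^Tg''b-\frac w2\operatorname{tr}(\Delta g''\Delta g'').$$

As quadratic forms in a direction $(\nu,\tau)\in\mathbb R^D\times\mathbb R$,

$$\operatorname{Hess}G\,(\nu,\tau)=\operatorname{Hess}g\,(\nu-\tau b,\tau)-\frac{w\tau^2}2\operatorname{tr}(\Delta g''\Delta g'').$$

If $g$ is good, then $g''\preceq0$, and the trace is the squared norm of $(-g'')^{1/2}\Delta(-g'')^{1/2}$. Hence $G$ is good, and so is $a_{j-1}$.

It follows that $u_0$ is good for every base chain and every direction, which is joint concavity. The first-order terms in (A.1), averaged along the Markov chain, give the derivative $-\frac12\sum_jw_j\,p_j\cdot\Delta_j$.

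**The bound (4).** Each $u_j$ is concave. Its Hessian is a tilted average of $\nabla^2u_{j+1}$ plus $m_j$ times a covariance matrix. Hence $-\|\nabla^2f\|_\infty I\preceq\nabla^2u_j\preceq0$ for all $j$.

By the martingale property,

$$p_{j+1}-p_j=\mathbb E\operatorname{Cov}\big(\nabla u_{j+1}(X_{j+1})\mid X_j\big).$$

The conditional law of $Z_j$ is a log-concave tilt of $N(0,C_j)$. The Brascamp–Lieb inequality [22] therefore bounds the variance of any function $F$ by the mean of $\nabla F^TC_j\nabla F$. Applying this to the components of $\nabla u_{j+1}$ gives (4). ∎

## Appendix B. Derivation of Lemma 3

Integration by parts and (F2) show that $L_{n,l}$ is Lipschitz in $h$ for the $L^1$ norm, uniformly in $n$ and $l$. Uniformly bounded monotone paths form a precompact set in $L^1$. It thus suffices to prove convergence for one fixed step path $h$.

Let $Y_{n,l}$ be the random logarithm in the definition of $L_{n,l}$, and put $a_{n,l}=\mathbb EY_{n,l}\ge0$. Let $\lambda(x)$ be the first term of (2). We must show that

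$$a_{n,l}/n\to\inf_x\{\lambda(x)-x\rho\}.$$

The upper bound follows by inserting $x$ and dropping the constraint.

By (F1), $a_{n+n',l+l'}\ge a_{n,l}+a_{n',l'}$. For a block size $b$, let $\hat a_b$ be the concave envelope of the function $l/b\mapsto a_{b,l}/b$. Tile all but a small fraction of the $n$ sites with blocks of the at most two types that realize $\hat a_b(d)$. Use the remaining sites to correct the number of negative labels. This gives

$$\liminf\frac{a_{n,l}}n\ge\hat a_b(d)=\inf_x\max_{l\le b}\Big\{\frac{a_{b,l}}b+x\Big(1-\frac{2l}b-\rho\Big)\Big\}.$$

By (F1) and Gaussian concentration, each $Y_{b,l}$ has fourth central moment $O(b^2)$. Hence $\mathbb E\max_l(Y_{b,l}-a_{b,l})=O(b^{3/4})$. Uniformly in $x$,

$$b\lambda(x)=\mathbb E\log\sum_le^{Y_{b,l}+x(b-2l)}\le\max_l\{a_{b,l}+x(b-2l)\}+O(b^{3/4}).$$

Letting $b\to\infty$ completes the proof. ∎

## Appendix C. Derivation of Lemma 4

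We first find $t\in[-1,1]^n$ with $(\Xi t)_\mu/\sqrt N\ge c_\mu-\kappa/8$ for all $\mu$. By the minimax theorem, such a $t$ exists if every nonnegative unit vector $b\in\mathbb R^P$ satisfies

$$\|\Xi^Tb\|_1/\sqrt N\ge b\cdot c-\frac\kappa8\|b\|_1 .$$

We have $b\cdot c\le\epsilon^{3/2}\sqrt N$. It therefore suffices to prove that $\|\Xi^Tb\|_1\ge\epsilon^{3/2}N$ on the set

$$\mathcal B=\{b:\ |b|=1,\ \|b\|_1\le8\epsilon^{3/2}\sqrt N/\kappa\}.$$

Let $\Xi_j$ be the independent columns of $\Xi$, and put $Y(b)=\sum_j\min(|\Xi_j\cdot b|,1)$. The Paley–Zygmund inequality gives $\mathbb EY(b)\ge c_0n$, with an absolute constant $c_0>0$. By symmetrization and contraction,

$$\mathbb E\sup_{\mathcal B}|Y-\mathbb EY|\le4\,\mathbb E\sup_{\mathcal B}|b\cdot U|,\qquad U=\sum_j\Xi_j .$$

The entries of $U$ are subgaussian with variance $O(n)$. Splitting them at height $\sqrt{n/\epsilon}$ bounds the right side by

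$$\frac{32\,\epsilon\sqrt{nN}}\kappa+C\sqrt{Pn}\;e^{-1/(C\epsilon)}.$$

For small $\epsilon$ this is at most $c_0n/4$. One column changes $\inf_{\mathcal B}Y$ by at most one. By the bounded differences inequality, with high probability $Y\ge c_0n/2\ge\epsilon^{3/2}N$ on all of $\mathcal B$. This event does not depend on $c$.

It remains to round $t$. We use Spencer's theorem together with the Lovász–Spencer–Vesztergombi bound on linear discrepancy [23]. For a matrix with bounded entries, $n$ columns and at most $P'\ge n$ rows, these state that every $t\in[-1,1]^n$ has a rounding $\tau\in\{\pm1\}^n$ with

$$\|\Xi(\tau-t)\|_\infty\le C\sqrt{n\log(2P'/n)} .$$

With $P'=\lceil\bar\alpha N\rceil$ and $\epsilon$ small, the right side is at most $\kappa\sqrt N/8$. ∎

## References

[1] W. Krauth and M. Mézard, J. Phys. France 50 (1989) 3057.

[2] H. Huang, K. Y. M. Wong and Y. Kabashima, J. Phys. A 46 (2013) 375002, arXiv:1304.2850.

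[3] H. Huang and Y. Kabashima, Phys. Rev. E 90 (2014) 052813.

[4] H. Daudé, M. Mézard, T. Mora and R. Zecchina, Theor. Comput. Sci. 393 (2008) 260.

[5] C. Baldassi, R. Della Vecchia, C. Lucibello and R. Zecchina, arXiv:1911.06756.

[6] J. Ding and N. Sun, STOC 2019; B. Huang, arXiv:2404.18902; Y. Shmalo, arXiv:2607.11010.

[7] M. Talagrand, *Mean Field Models for Spin Glasses*, vols. I and II, Springer, 2011.

[8] E. Bolthausen, S. Nakajima, N. Sun and C. Xu, COLT 2022.

[9] W. Perkins and C. Xu, STOC 2021; E. Abbe, S. Li and A. Sly, FOCS 2021.

[10] S. Gong and S. Li, *Strong freezing in binary perceptron models*, arXiv:2610.06275.

[11] OpenAI, *The free energy of the Ising random perceptron*, preprint, 2026, github.com/openai/math.

[12] H.-B. Chen and J.-C. Mourrat, arXiv:2611.20870.

[13] H.-B. Chen, V. Issa and J.-C. Mourrat, arXiv:2606.16636; J. Boursier and J.-C. Mourrat, arXiv:2610.18350.

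[14] H.-B. Chen, F.-H. Ho and V. Issa, arXiv:2610.18744.

[15] F. Camilli, P. Contucci, F. Gerace and E. Mingione, arXiv:2608.04882; F. Camilli, P. Contucci and E. Mingione, arXiv:2612.04291.

[16] F. Guerra, Commun. Math. Phys. 233 (2003) 1; J.-C. Mourrat, Probab. Math. Phys. 2 (2021) 281.

[17] M. Aizenman, R. Sims and S. L. Starr, Phys. Rev. B 68 (2003) 214403.

[18] D. Panchenko, *The Sherrington–Kirkpatrick Model*, Springer, 2013.

[19] D. Panchenko, Ann. Probab. 46 (2018) 829; Ann. Probab. 46 (2018) 865, Section 5.

[20] J. H. Kim and J. R. Roche, J. Comput. Syst. Sci. 56 (1998) 223.

[21] S. Li, T. Schramm and K. Zhou, STOC 2025.

[22] A. Prékopa, Acta Sci. Math. (Szeged) 34 (1973) 335; H. J. Brascamp and E. H. Lieb, J. Funct. Anal. 22 (1976) 366.

[23] J. Spencer, Trans. Amer. Math. Soc. 289 (1985) 679; L. Lovász, J. Spencer and K. Vesztergombi, European J. Combin. 7 (1986) 151.
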